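\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}
\newcommand{\mm}{\mathbf{M}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\NA}{\mathrm{NA}}
\newcommand{\DF}{\mathrm{DF}}
\newcommand{\MA}{\mathrm{MA}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Ric}{Ric}

\begin{document}

\title[Convex Calabi type functionals]{Sharp lower bounds for convex Calabi type functionals and prescribed distributions of scalar curvature}
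\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Xia expressed the infimum of the Calabi energy through the slopes of the K-energy along geodesic rays. We show that these slopes govern the whole distribution of the scalar curvature. For each smooth function $f\neq0$ of mean zero we find a sharp threshold for $\lambda$, above which $\bar S+\lambda f$ is, up to a volume-preserving change of variables, the scalar curvature of a smooth metric in the given K\"ahler class. We deduce the exact infimum of every continuous convex functional of the rearranged scalar curvature. On a polarized manifold, thresholds and infima are computed by test configurations. In particular, the $L^p$ form of Donaldson's conjecture holds for all $1\le p\le\infty$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection*{Motivation}
Let $(X,\omega)$ be a compact connected K\"ahler manifold of dimension $n\ge1$, and let $\cH$ be its space of smooth K\"ahler potentials. For $\varphi\in\cH$ put $\mu_\varphi=\omega_\varphi^n/\int_X\omega^n$, and put $\mu=\mu_0$. Denote the scalar curvature by $S(\varphi)$ and its mean by $\bar S$.

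When $\omega\in c_1(L)$, Donaldson \cite{Don05} bounded the Calabi energy $\|S(\varphi)-\bar S\|_{L^2(\mu_\varphi)}$ from below in terms of test configurations, and he predicted that the bound is optimal. Xia \cite[Theorem 1.1(1)]{Xia21} proved the metric version
\begin{equation}\label{eq:xia}
\inf_{\cE^2}|\partial M|=\max_{\ell\in\cR^2\setminus\{0\}}\frac{-\mm(\ell)}{d_2(\ell_0,\ell_1)}.
\end{equation}
Here $M$ is the K-energy, its metric slope $|\partial M|$ extends the Calabi energy, $\cR^p$ is the space of geodesic rays in $\cE^p$ starting at $0$, and $\mm(\ell)=\lim_{t\to\infty}M(\ell_t)/t$.

Scalar curvature is a moment map, and its distribution plays the role of the spectrum of a Hermitian matrix. From this point of view, \eqref{eq:xia} computes one number, the distance from the origin to a moment polytope. We determine the polytope itself.

\subsection*{Statement of the main results}
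The \emph{profile} $g^*$ of an integrable function $g$ on a probability space is the nondecreasing function on $(0,1)$ with the same distribution. Let
\[
\cP=\Big\{q\in C^0([0,1]):\ q\text{ is nondecreasing},\ \int_0^1q=0\Big\},\qquad \langle q,Q\rangle=\int_0^1qQ .
\]
The cone $\cP$ carries the uniform topology. For $\varphi\in\cH$, let $\sigma_\varphi\in\cP$ be the profile of $S(\varphi)-\bar S$ with respect to $\mu_\varphi$.

Every ray $\ell\in\cR^1$ has a velocity profile $Q_\ell\in L^1(0,1)$; see Section~\ref{ss:profile}. For a test configuration $(\cX,\cL)$, always normal and ample, $Q_{\cX,\cL}$ is the nondecreasing function whose distribution is the Duistermaat--Heckman measure.

\begin{theorem}\label{thm:main}
Let $\Phi:\cP\to\R$ be convex and continuous, and set
\[
\Phi^*(Q)=\sup_{q\in\cP}\big(\langle q,Q\rangle-\Phi(q)\big).
\]

1. We have
\[
\inf_{\varphi\in\cH}\Phi(\sigma_\varphi)=\max_{\ell\in\cR^1}\big(-\mm(\ell)-\Phi^*(Q_\ell)\big).
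\]

2. If $\omega\in c_1(L)$ for an ample line bundle $L$, then
\[
\inf_{\varphi\in\cH}\Phi(\sigma_\varphi)=\sup_{(\cX,\cL),\ a\ge0}\big(-a\,\DF(\cX,\cL)-\Phi^*(aQ_{\cX,\cL})\big).
\]
\end{theorem}

The theorem applies to $\int_X\theta(S(\varphi))\,d\mu_\varphi$ for every convex $\theta:\R\to\R$, without any growth condition. It also applies to $\max S$, to $-\min S$, and to all rearrangement-invariant norms of $S-\bar S$. Put $\|Q\|_{(r)}=\min_{c\in\R}\|Q-c\|_{L^r}$.

\begin{corollary}\label{cor:Lp}
Let $1\le p\le\infty$ and $1/p+1/r=1$. Then
\[
\inf_{\varphi\in\cH}\|S(\varphi)-\bar S\|_{L^p(\mu_\varphi)}=\max\{-\mm(\ell):\ell\in\cR^1,\ \|Q_\ell\|_{(r)}\le1\}.
\]
If $\omega\in c_1(L)$, this number equals
\[
\max\Big(0,\ \sup_{(\cX,\cL)\text{ non-trivial}}\frac{-\DF(\cX,\cL)}{\|Q_{\cX,\cL}\|_{(r)}}\Big).
\]
\end{corollary}

The next corollary is an analogue of Kirwan's convexity theorem \cite{Kir84}.

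\begin{corollary}\label{cor:convex}
The closure of $\{\sigma_\varphi:\varphi\in\cH\}$ in $\cP$ is the convex set
\[
\{q\in\cP:\ \mm(\ell)+\langle q,Q_\ell\rangle\ge0\text{ for all }\ell\in\cR^1\}.
\]
If $\omega\in c_1(L)$, it is cut out by the inequalities $\DF(\cX,\cL)+\langle q,Q_{\cX,\cL}\rangle\ge0$.
\end{corollary}

Behind these statements is an exact existence theorem. For $f\in C^\infty(X)\setminus\{0\}$ with $\int_Xf\,d\mu=0$ and for $\lambda>0$, consider the system
\begin{equation}\label{eq:KW}
S(\varphi)=\bar S+\lambda\,f\circ\Psi,\qquad \Psi^*\omega^n=\omega_\varphi^n .
\end{equation}
The unknowns are $\varphi\in\cH$ and a diffeomorphism $\Psi$ of $X$. Define
\[
\lambda(f)=\sup\{-\mm(\ell):\ \ell\in\cR^1,\ \langle f^*,Q_\ell\rangle\le1\}.
\]

\begin{theorem}\label{thm:KW}
We have $0\le\lambda(f)<\infty$, and the following hold.

1. The system \eqref{eq:KW} is solvable for every $\lambda>\lambda(f)$ and for no $\lambda<\lambda(f)$.

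2. If $(\varphi,\Psi)$ solves \eqref{eq:KW} with $\lambda=\lambda(f)>0$, then $\omega_\varphi$ has a non-constant Killing potential. Hence, if no non-zero holomorphic vector field on $X$ has a zero, \eqref{eq:KW} is solvable if and only if $\lambda>\lambda(f)$.

3. If $\omega\in c_1(L)$, then
\[
\lambda(f)=\max\Big(0,\ \sup_{(\cX,\cL)\text{ non-trivial}}\frac{-\DF(\cX,\cL)}{\langle f^*,Q_{\cX,\cL}\rangle}\Big).
\]
\end{theorem}

\begin{corollary}\label{cor:semi}
Let $\omega\in c_1(L)$. Then $(X,L)$ is K-semistable if and only if, for every non-constant $g\in C^\infty(X)$ with $\int_Xg\,d\mu=\bar S$, there are $\varphi\in\cH$ and a diffeomorphism $\Psi$ with $S(\varphi)=g\circ\Psi$ and $\Psi^*\omega^n=\omega_\varphi^n$.
\end{corollary}

\subsection*{Relations to other results}
Hisamoto \cite{His26} and Li--Wang \cite{LW26} showed that the infimum in \eqref{eq:xia} can be taken over $\cH$. Hisamoto also replaced rays by test configurations, and so proved Donaldson's conjecture. This is the case $p=2$ of Corollary~\ref{cor:Lp}. Zhang \cite{Zha26} proved the first identity of that corollary for $1<p\le\infty$. Sha \cite{Sha26} related positive scalar curvature in a K\"ahler class to a shifted form of K-stability; compare Section~\ref{ss:min}.

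Each of these results controls one numerical quantity attached to the scalar curvature. To our knowledge, Theorem~\ref{thm:main} for general $\Phi$, Theorem~\ref{thm:KW}, and Corollaries~\ref{cor:convex} and~\ref{cor:semi} are new. Among the $L^p$ norms, Corollary~\ref{cor:Lp} adds the case $p=1$ and the formula with test configurations for $p\ne2$. For $p=\infty$ that formula can also be deduced from \cite{Zha26,Li22,Tru26}. A finite-dimensional counterpart of Theorem~\ref{thm:main} is Hirai's duality theorem on Hadamard manifolds \cite{Hir25}. Prescribing curvature up to a diffeomorphism goes back to Kazdan--Warner \cite{KW75}.

Our proof borrows several ideas. Applying degree theory and the Chen--Cheng estimates to an equation whose right-hand side depends on a geodesic velocity is the method of \cite{His26,Zha26}; see also \cite{LW26}. We use the continuity path of those two papers, and Zhang's observation that an approximate dual of the velocity suffices. Rays are extracted as in \cite{DH17,Xia21}. The passage to test configurations rests on the work of Li \cite{Li22} and on Trusiani's entropy regularization \cite{Tru26}.

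We add three ingredients: a family of geodesically convex functionals indexed by profiles (Proposition~\ref{prop:profile}), a continuous choice of almost optimal volume-preserving rearrangements (Lemma~\ref{lem:select}), and an approximation of rays by test configurations \emph{from above} (Proposition~\ref{prop:above}).

\section{Preliminaries on Mabuchi geometry and profiles}

\subsection{Finite energy class and functionals}
We use $dd^c=\frac{i}{2\pi}\partial\bar\partial$, $\Ric\omega=-dd^c\log\omega^n$, $\Delta_\varphi=\tr_\varphi dd^c$ and $S(\varphi)=\tr_\varphi\Ric\omega_\varphi$. Geodesics in $(\cE^1,d_1)$ are always finite energy geodesics. Let $E$ be the Monge--Amp\`ere energy, with $E(c)=c$ for constants $c$, and let $H$ be the entropy relative to $\mu$. Put
\[
N(u)=d_1(u,E(u)).
\]
For a smooth closed real $(1,1)$-form $\chi$, let $\bar\chi$ be the mean of $\tr_\varphi\chi$. Let $J_\chi$ be the functional with $J_\chi(0)=0$ and differential $(\tr_\varphi\chi-\bar\chi)\mu_\varphi$. Then $M=H-J_{\Ric\omega}$. We use the following facts; see also the survey \cite{Dar19}.

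\smallskip
(F1) The geodesic $(u_t)_{t\in[0,1]}$ between two points of $\cH$ is $C^{1,1}$ \cite{CTW17}. The distribution of $\dot u_t$ under $\mu_{u_t}$ is independent of $t$ \cite{Ber18}. Its mean is $E(u_1)-E(u_0)$, and its first absolute moment is $d_1(u_0,u_1)$ \cite{Dar15}.

(F2) $E$ is $1$-Lipschitz and affine along geodesics, and $u\mapsto\sup_Xu$ is continuous on $\cE^1$. If $P(u,v)$ is the psh envelope of $\min(u,v)$, then $d_1(u,v)=E(u)+E(v)-2E(P(u,v))$ \cite{Dar15}. Geodesics depend continuously on their endpoints, and $t\mapsto d_1(u_t,v_t)$ is convex for any two geodesics \cite[Propositions 4.3 and 5.1]{BDL17}.

(F3) We have $|J_\chi|\le C_\chi(1+N)$ and $J_\omega\ge C^{-1}N-C$. The functional $M$ is lsc and geodesically convex on $\cE^1$, and each $u\in\cE^1$ is a limit of $u_j\in\cH$ with $M(u_j)\to M(u)$ \cite{BB17,BDL17}. The sets $\{M\le C,\ d_1(0,\cdot)\le C\}$ are compact \cite{BBEGZ19,BDL17}.

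(F4) If $\chi$ is K\"ahler, $s\ge0$, and $(u_t)$ is the geodesic from $\varphi\in\cH$ to $u\in\cH$, then by \cite{BB17} and \cite[Lemma 3.3]{BDL20},
\[
(M+sJ_\chi)(u)-(M+sJ_\chi)(\varphi)\ge-\int_X\big(S(\varphi)-\bar S-s(\tr_\varphi\chi-\bar\chi)\big)\dot u_0\,d\mu_\varphi .
\]

(F5) Let $\varphi\in\cH$ and $F=\log(\mu_\varphi/\mu)$. Suppose that $\Delta_\varphi F=\tr_\varphi\eta-k$ for a smooth closed real $(1,1)$-form $\eta$ and a smooth function $k$. Then for each $p<\infty$, the norms $\|\varphi-\sup\varphi\|_{W^{4,p}}$ and $\|F\|_{W^{2,p}}$ are bounded in terms of $(X,\omega)$, $p$, and upper bounds for $\|\eta\|_{C^0}$, $\|k\|_{C^0}$ and $H(\varphi)$. This is due to Chen--Cheng \cite{CC21}. (For $n=1$ it follows from linear theory, since $\Delta_0F$ is bounded in $L\log L$.)

\smallskip
Recall also that $g\mapsto g^*$ preserves order and contracts every $L^p$ distance, and that $\int gh\le\langle g^*,h^*\rangle$ by the Hardy--Littlewood inequality.

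\subsection{Profiles of potentials and rays}\label{ss:profile}
For $u\in\cH$, let $Q_u$ be the profile of the velocity of the geodesic from $0$ to $u$, as in (F1). For a nondecreasing $Q\in L^1(0,1)$ with mean $e$, put
\[
\widehat Q(s)=\int_s^1(Q-e)=\int_0^s(e-Q).
\]
This function is concave, vanishes at $0$ and $1$, and has maximum $\frac12\|Q-e\|_{L^1}$. Integration by parts gives
\begin{equation}\label{eq:parts}
\langle q,Q\rangle=\int_0^1\widehat Q\,dq,\qquad q\in\cP .
\end{equation}

\begin{proposition}\label{prop:profile}
The map $u\mapsto Q_u$ extends to a continuous map $\cE^1\to L^1(0,1)$ with the following properties.
\begin{enumerate}
\item $Q_{u+c}=Q_u+c$, $\int Q_u=E(u)$ and $\|Q_u-c\|_{L^1}=d_1(u,c)$. Along a geodesic starting at $0$, we have $Q_{u_t}=tQ_{u_1}$.
\item If $u\le v$, then $Q_u\le Q_v$. Moreover, $\operatorname{ess\,sup}Q_u=\sup_Xu$.
\item For $q\in\cP$, the functional $b_q(u):=\langle q,Q_u\rangle$ is geodesically convex. It satisfies $c_qN\le b_q\le\|q\|_\infty N$, where $c_q>0$ if $q\ne0$.
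\end{enumerate}
\end{proposition}

\begin{proof}
For $u\in\cH$, the first three identities follow from (F1). Put $\Gamma_u(s)=\int_s^1Q_u$. As $Q_u$ is nondecreasing, $\Gamma_u(s)=\inf_c\{(1-s)c+\int(Q_u-c)_+\}$. This reads
\begin{equation}\label{eq:Gamma}
\Gamma_u(s)=\inf_{c\in\R}\Big\{\Big(\frac12-s\Big)c+\frac{d_1(u,c)+E(u)}2\Big\},\qquad s\in[0,1].
\end{equation}
Use \eqref{eq:Gamma} to define $\Gamma_u$ for $u\in\cE^1$. Then $\|\Gamma_u-\Gamma_v\|_\infty\le d_1(u,v)$, so $\Gamma_u$ is continuous and concave on $[0,1]$. Set $Q_u=-\Gamma_u'$.

If $u_j\to u$, then $Q_{u_j}\to Q_u$ almost everywhere by concavity. The norms $\|Q_{u_j}\|_{L^1}=2\max\Gamma_{u_j}-\Gamma_{u_j}(0)$ converge to $\|Q_u\|_{L^1}$, so the convergence holds in $L^1$. The first three identities thus extend to $\cE^1$. If $(u_t)$ is a geodesic starting at $0$, so is $(u_t-tc)$. Hence $d_1(u_t,tc)=t\,d_1(u_1,c)$, and \eqref{eq:Gamma} gives $\Gamma_{u_t}=t\Gamma_{u_1}$.

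(2) On $\cH$, monotonicity follows by comparing the two geodesics and their initial velocities. In general, take $u_k\searrow u$ and $v_j\searrow v$ with $u_k,v_j\in\cH$. Dini's lemma gives $u_k\le v_j+1/j$ for large $k$, and we pass to the limit. In particular $Q_u\le\sup u$. Conversely, if $Q_u\le c$, then $d_1(u,c)=c-E(u)$. By (F2), $E(P(u,c))=E(u)$, so $u=P(u,c)\le c$.

(3) Let $(u_t)$ be a geodesic. Affine paths of constants are geodesics, so $(t,c)\mapsto d_1(u_t,c)$ is jointly convex by (F2). By \eqref{eq:Gamma}, $\widehat Q_{u_t}(s)=\Gamma_{u_t}(s)-(1-s)E(u_t)$ is convex in $t$. By \eqref{eq:parts}, so is $b_q(u_t)$. The upper bound holds because $N(u)=\|Q_u-E(u)\|_{L^1}$. Concavity gives $\widehat Q_u(s)\ge\frac12\min(s,1-s)N(u)$, which yields the lower bound with $c_q=\frac12\int\min(s,1-s)\,dq$.
\end{proof}

For $\ell\in\cR^1$ we put $Q_\ell=Q_{\ell_1}$. Decreasing approximation shows that $\|Q_\ell\|_{L^r}=d_r(0,\ell_1)$ for $\ell\in\cR^r$. Replacing $\ell_t$ by $\ell_{at}$ multiplies both $Q_\ell$ and $\mm(\ell)$ by $a$.

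\subsection{Moment-weight inequality}

\begin{proposition}\label{prop:mw}
For all $\varphi\in\cH$ and $\ell\in\cR^1$, we have $\mm(\ell)+\langle\sigma_\varphi,Q_\ell\rangle\ge0$.
\end{proposition}

\begin{proof}
Let $u\in\cH$, and let $Q'$ be the velocity profile of the geodesic from $\varphi$ to $u$. By (F4) and the Hardy--Littlewood inequality, $M(u)\ge M(\varphi)-\langle\sigma_\varphi,Q'\rangle$.

The function $\int_s^1Q'$ is given by \eqref{eq:Gamma} with $d_1(u,\varphi+c)$ and $E(u)-E(\varphi)$ in place of $d_1(u,c)$ and $E(u)$. Hence $|\widehat{Q'}-\widehat Q_u|\le2d_1(0,\varphi)$. By \eqref{eq:parts}, $M+b_{\sigma_\varphi}$ is bounded below on $\cH$, and then on $\cE^1$ by (F3). Evaluate at $\ell_t$, divide by $t$, and let $t\to\infty$.
\end{proof}

\section{Approximation by diffeomorphisms and by test configurations}

\subsection{Volume-preserving rearrangements}
Let $\cG$ be the group of diffeomorphisms preserving $\mu$, with the $C^\infty$ topology. A \emph{ball} means a smoothly embedded closed $2n$-disc.

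We use a classical fact, which underlies the approximation of permutations by diffeomorphisms; compare \cite{AK70,BG03}. Let $B_1,\dots,B_k$ be disjoint balls of equal volume in a connected open set $Y\subset X$. Then every permutation of the sets $B_i$ is realized by the endpoint of a path in $\cG$ that starts at the identity and is supported in $Y$.

Indeed, since $2n\ge2$, the disc theorem gives such a path $\kappa_s$ of compactly supported diffeomorphisms of $Y$. The form $\kappa_1^*\mu-\mu$ has integral zero on $Y$ and on each $B_i$. So it has a compactly supported primitive whose pull-back to each $\partial B_i$ vanishes. Moser's argument then deforms $\kappa_1$ into an element of $\cG$ inducing the same permutation. Moser's argument with parameters moves the whole path into $\cG$, keeping its endpoints.

\begin{lemma}\label{lem:select}
Let $f\in C^\infty(X)$ and let $\cK\subset C^0(X)$ be compact. There is a continuous map $g:C^0(X)\to C^\infty(X)$ such that:
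\begin{enumerate}
\item each $g(v)$ is a finite convex combination of functions $f\circ\Theta$ with $\Theta\in\cG$;
\item $\int_Xg(v)\,v\,d\mu>\langle f^*,v^*\rangle-1$ for all $v$;
\item for $v\in\cK$, we have $g(v)=f\circ\Theta_v$ for some $\Theta_v\in\cG$.
\end{enumerate}
\end{lemma}

\begin{proof}
We first construct a continuous map $v\mapsto\Theta_v$ from $C^0(X)$ to $\cG$ such that $f\circ\Theta_v$ satisfies (2) for $v\in\cK$. Fix $\varepsilon>0$. Below, the constants in $O(\varepsilon)$ depend only on uniform bounds for $f$ and $\cK$.

Choose disjoint balls $C_1,\dots,C_k$ of equal volume and of total measure at least $1-\varepsilon$, on each of which $f$ and every $v\in\cK$ oscillate by less than $\varepsilon$. They are obtained by subdividing a Vitali family of small balls. Pick $x_i\in C_i$, list the permutations of $\{1,\dots,k\}$ as $\pi_1,\dots,\pi_r$, and put
\[
A_a(v)=\frac1k\sum_if(x_{\pi_a(i)})\,v(x_i).
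\]
The profiles of $f$ and of $v\in\cK$ are $O(\varepsilon)$-close in $L^1$ to their profiles for the uniform measure on $\{x_i\}$. Thus $\max_aA_a(v)=\langle f^*,v^*\rangle+O(\varepsilon)$. Let $(p_a(v))_a$ be the probability vector proportional to $(A_a(v)-\max_bA_b(v)+\varepsilon)_+$. It is continuous in $v$, and
\begin{equation}\label{eq:mix}
\sum_ap_a(v)A_a(v)=\langle f^*,v^*\rangle+O(\varepsilon),\qquad v\in\cK .
\end{equation}

Take an integer $m\ge r/\varepsilon$. In each $C_i$ choose disjoint balls $B_{i1},\dots,B_{im}$, so that all $km$ balls have equal volume and their total measure is at least $1-2\varepsilon$. Call $\bigcup_iB_{ij}$ the $j$-th layer. The complement of the other layers is connected. So there is a continuous path $\gamma_j:[1,r]\to\cG$ that fixes the other layers pointwise and satisfies $\gamma_j(a)(B_{ij})=B_{\pi_a(i)j}$ for every integer $a$. Put
\[
L_a=m(p_1+\dots+p_a),\qquad a_j(v)=1+\sum_{a=1}^{r-1}\min\{(j-L_a)_+,1\},
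\]
with $L_0=0$, and define
\[
\Theta_v=\gamma_1(a_1(v))\circ\dots\circ\gamma_m(a_m(v)).
\]
This is continuous in $v$. If $[j-1,j]\subset[L_{a-1},L_a]$, then $a_j(v)=a$, and $\Theta_v$ maps $B_{ij}$ onto $B_{\pi_a(i)j}$ for every $i$. For a given $a$, the number of such $j$ lies between $mp_a-2$ and $mp_a$. The complement of all these layers has measure $O(\varepsilon)$. Hence, for $v\in\cK$,
\[
\int_X(f\circ\Theta_v)\,v\,d\mu=\sum_ap_a(v)A_a(v)+O(\varepsilon).
\]
By \eqref{eq:mix}, for small $\varepsilon$ the function $f\circ\Theta_v$ satisfies (2) on an open set $O\supset\cK$.

For $v_0\notin\cK$, the same construction applied to $\{v_0\}$ gives one $\Theta\in\cG$ such that $f\circ\Theta$ satisfies (2) on a neighbourhood of $v_0$ disjoint from $\cK$. Glue these choices by a locally finite partition of unity subordinate to $O$ and these neighbourhoods. Condition (2) is preserved under convex combinations.
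\end{proof}

\subsection{Test configurations above a ray}
In this subsection $\omega\in c_1(L)$. We use non-Archimedean pluripotential theory over the trivially valued field $\mathbb C$, as in \cite{BJ22}. Test configurations define the subset $\cH^{\NA}\subset\cE^{1,\NA}$. Let $A$ be the log discrepancy. The functional $M^{\NA}$ is the sum of $H^{\NA}(\phi)=\int A\,d\MA(\phi)$ and a strongly continuous functional. We need the following results.

\smallskip
(N1) Each $\phi\in\cE^{1,\NA}$ has an associated maximal ray $\ell^\phi\in\cR^1$. The correspondence preserves order, and $E(\ell^\phi_1)=E^{\NA}(\phi)$ \cite[Section 6]{BBJ21}. Every ray with $\mm(\ell)<\infty$ is of this form, and $M^{\NA}(\phi)\le\mm(\ell^\phi)$ \cite[Theorems 1.2 and 1.7]{Li22}.

(N2) The ray $\ell$ of a test configuration satisfies $Q_\ell=Q_{\cX,\cL}$ \cite{His16} and $\mm(\ell)\le M^{\NA}(\cX,\cL)\le\DF(\cX,\cL)$ \cite[Proposition 5.1]{Xia21}. The normalized base change of sufficiently divisible degree $d$ has profile $dQ_{\cX,\cL}$ and Donaldson--Futaki invariant $dM^{\NA}(\cX,\cL)$ \cite{BHJ17}.

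(N3) If $H^{\NA}(\phi)<\infty$, there are $\phi_j\to\phi$ strongly such that $H^{\NA}(\phi_j)\to H^{\NA}(\phi)$ and each $\MA(\phi_j)$ is carried by finitely many divisorial valuations \cite[Proposition 6.3]{Li22}.

(N4) The quantity
\[
J(\phi,\psi)=E^{\NA}(\phi)-E^{\NA}(\psi)+\int(\psi-\phi)\,d\MA(\phi)\ge0
\]
is symmetric and satisfies the triangle inequality, both up to a dimensional factor. Strong convergence $\psi_j\to\phi$ is equivalent to $J(\phi,\psi_j)\to0$ together with $\sup\psi_j\to\sup\phi$ \cite{BJ22}.

(N5) Let $\mathcal Y\to X\times\mathbb P^1$ be a smooth projective $\mathbb C^*$-equivariant model, isomorphic to the product away from its snc central fibre $\mathcal Y_0=\sum_{i=0}^rb_iE_i$. Let $v_i$ be the restriction of $b_i^{-1}\operatorname{ord}_{E_i}$ to $\mathbb C(X)$, with $v_0$ the trivial valuation. For $t\in\R^{r+1}$ let
\[
\psi_t=\sup\{\psi\text{ psh}:\ \psi(v_i)\le t_i\text{ for all }i\}.
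\]
This is the psh envelope of the model function of $\sum b_it_iE_i$. It is continuous and psh, and $\MA(\psi_t)$ is carried by $\{v_i\}$. Its mass at $v_i$ is $\partial E^{\NA}(\psi_t)/\partial t_i$, and this mass is continuous in $t$ \cite{BJ22,Li23}.

\smallskip
The next lemma is due to Trusiani, who shows in the proof of \cite[Theorem B]{Tru26} that base ideals regularize the entropy. We include a short variant of his Jacobian argument, since we need the uniform convergence.

\begin{lemma}\label{lem:Tru}
For rational $t$, the function $\psi=\psi_t$ is a uniform limit of functions $\psi^m\in\cH^{\NA}$ with $H^{\NA}(\psi^m)\to H^{\NA}(\psi)$.
\end{lemma}

\begin{proof}
After adding a constant, all $t_i$ are positive. Put $D=\sum b_it_iE_i$ and $\mathcal M=L_{\mathcal Y}+D$, a big $\mathbb Q$-line bundle. Let $m$ run through the multiples of a sufficiently divisible integer, and let $\mathfrak a_m$ be the base ideal of $m\mathcal M$. Write $\tau$ for the coordinate on $\mathbb P^1$, and $\tilde v$ for the Gauss extension of $v$, so that $\tilde v(\tau)=1$. The functions
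\[
\psi^m(v)=\tilde v(D)-\tilde v(\mathfrak a_m)/m
\]
lie in $\cH^{\NA}$, satisfy $\psi^m(v)\le\psi(v)\le\tilde v(D)$, and converge pointwise to $\psi$ \cite{BJ22,Li23}.

\emph{Uniform convergence.} Let $\mathcal J_m=\mathcal J(\|m\mathcal M\|)$ be the asymptotic multiplier ideal. By \cite[Chapter 11]{Laz04}, $\mathfrak a_{lm}\subset\mathcal J_m^l$, and $\mathcal O(m\mathcal M+G)\otimes\mathcal J_m$ is globally generated for a fixed line bundle $G$. Fix a large divisible $k$ such that $k\mathcal M-G$ has no base point outside $\mathcal Y_0$. Then $\tau^c\mathcal J_m\subset\mathfrak a_{m+k}$ near $\mathcal Y_0$, with $c$ independent of $m$. Therefore
\[
(m+k)\psi^{m+k}(v)\ge m\psi^{lm}(v)+k\tilde v(D)-c.
\]
Letting $l\to\infty$, we obtain for large $m$
\begin{equation}\label{eq:rate}
0\le\psi-\psi^m\le c/m .
\end{equation}

\emph{Convergence of masses.} By \cite[Theorem 1.1]{Li23}, the mass of $\MA(\psi)$ at $v_i$ is $b_i\operatorname{vol}_{\mathcal Y|E_i}(\mathcal M)/(L^n)$ when $E_i\not\subset\mathbf B_+(\mathcal M)$, and is zero otherwise. In the first case it is the limit of the masses of $\MA(\psi^m)$ at $v_i$, because restricted volumes are limits of moving intersection numbers \cite[Theorem 2.13]{ELMNP09}. All the measures have mass one, so $\MA(\psi^m)\to\MA(\psi)$ in total variation. It remains to bound $A$ on their supports, uniformly in $m$.

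\emph{Bound for the discrepancies.} A point $w$ in the support of $\MA(\psi^m)$ comes from a component $Z$ of the central fibre of an equivariant resolution of $\mathfrak a_m$, on which the moving part of $|m\mathcal M|$ is generically finite. So there are sections $\tau^{-\lambda_j}s_j$ of $m\mathcal M$, with $s_j\in H^0(X,mL)$ and $0\le j\le n$, that each generate the moving part generically along $Z$ and whose ratios $y_1,\dots,y_n$ are algebraically independent on $Z$. In particular,
\[
\lambda_j-w(s_j)=m\psi^m(w),\qquad \lambda_j-v_i(s_j)\le mt_i .
\]
Let $\Omega=\bigwedge_{j\ge1}d\log(s_j/s_0)$. The Wronskian $W=s_0\cdots s_n\Omega$ is a holomorphic section of $K_X+(n+1)mL$. The form
\[
d\log\tau\wedge\Omega=d\log\tau\wedge d\log y_1\wedge\dots\wedge d\log y_n
\]
has at most a simple pole along any divisor, and has non-zero residue along $Z$. Along a central component with multiplicity $b$ and valuation $v$, its order is $b\big(A(v)+v(W)-\sum_jv(s_j)\big)-1$. Thus
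\[
A(w)+w(W)=\sum_jw(s_j),\qquad A(v_i)+v_i(W)\ge\sum_jv_i(s_j).
\]
Fix $k'>0$ with $k'L-K_X$ free, and choose a section $s$ of it with $w(s)=0$. Put $a=\max_iA(v_i)$. The psh function
\[
v\longmapsto\frac{\sum_j\lambda_j-a-v(Ws)}{(n+1)m+k'}
\]
is at most $t_i$ at each $v_i$, so it is at most $\psi$. Evaluating at $w$ and using \eqref{eq:rate}, we find $A(w)\le a+(n+1)c+k'\sup\psi$.
\end{proof}

Strong convergence controls profiles only in $L^1$, where $\Phi^*$ need not be continuous. The following one-sided approximation overcomes this. It is an algebraic counterpart of the decreasing approximation by $C^{1,\bar1}$ rays in \cite[Theorem 1.5]{DL20}.

\begin{proposition}\label{prop:above}
Let $\ell\in\cR^1$ with $\mm(\ell)<\infty$. There are test configurations $(\cX_j,\cL_j)$ whose rays $\ell^j$ satisfy
\[
\ell^j\ge\ell,\qquad d_1(\ell^j_1,\ell_1)\to0,\qquad \limsup_jM^{\NA}(\cX_j,\cL_j)\le\mm(\ell).
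\]
If $Q_\ell$ is not constant and $0<\theta<1$, then for all large $j$,
\begin{equation}\label{eq:major}
\theta\langle q,Q_{\ell^j}\rangle\le\langle q,Q_\ell\rangle\qquad\text{for every }q\in\cP .
\end{equation}
\end{proposition}

\begin{proof}
Write $\ell=\ell^\phi$ by (N1). For the first assertion, it suffices to approximate $\phi$ strongly from above by elements of $\cH^{\NA}$ whose entropies have upper limit at most $H^{\NA}(\phi)$. Since $\cH^{\NA}$ is stable under adding rational constants, we may assume $\sup\phi=0$.

Take $\phi_j$ from (N3) and fix $j$. Choose $\mathcal Y$ as in (N5) such that $\nu:=\MA(\phi_j)=\sum_ia_i\delta_{v_i}$, where $a_i\ge0$. We maximize
\[
E^{\NA}(\psi_t)-\sum_ia_it_i\qquad\text{subject to}\qquad t_0=0,\quad t_i\ge\phi(v_i)\ \ (i\ge1).
\]
Psh functions attain their supremum at $v_0$, so $\phi\le\psi_t\le0$ for all such $t$. Replacing $t_i$ by $\min(t_i,0)$ does not change $\psi_t$ and does not decrease the objective. Hence a maximizer $t$ exists. Put $\phi_j'=\psi_t$.

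Each $t_i$ with $i\ge1$ may be increased, so (N5) gives $\MA(\phi_j')(\{v_i\})\le a_i$ for $i\ge1$. As $A\ge0$ and $A(v_0)=0$, we get
\[
H^{\NA}(\phi_j')\le H^{\NA}(\phi_j).
\]
Comparing $t$ with the admissible vector $(\phi(v_i))_i$ gives
\[
E^{\NA}(\phi'_j)-\int\phi_j'\,d\nu\ \ge\ E^{\NA}(\psi_t)-\sum_ia_it_i\ \ge\ E^{\NA}(\phi)-\int\phi\,d\nu .
\]
This says $J(\phi_j,\phi_j')\le J(\phi_j,\phi)$. By (N4), $\phi_j'\to\phi$ strongly. Now increase $t$ slightly to a rational vector, apply Lemma~\ref{lem:Tru}, and add a small rational constant to stay above $\phi$. This proves the first assertion.

For \eqref{eq:major}, write $Q=Q_\ell$ and $Q_j=Q_{\ell^j}$, with means $e$ and $e_j\ge e$. By \eqref{eq:parts}, it suffices to show $\theta\widehat Q_j\le\widehat Q$. Proposition~\ref{prop:profile}(2) gives
\[
\widehat Q_j(s)\le(1-s)(\sup\ell^j_1-e),\qquad \widehat Q_j(s)\le\widehat Q(s)+s(e_j-e).
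\]
It also gives $\widehat Q(s)/(1-s)\to\sup\ell_1-e>0$ as $s\to1$. Since $\sup\ell_1^j\to\sup\ell_1$, the first bound proves the claim on a fixed interval $[s_0,1]$, with $0<s_0<1$, for large $j$. On $[0,s_0]$, concavity gives $\widehat Q(s)\ge s\widehat Q(s_0)/s_0$. Since $e_j\to e$, the second bound proves the claim there.
\end{proof}

\section{Proof of the main theorems}

\subsection{Analogue in finite dimensions}
Let $G$ be a smooth convex function on $\R^k$, with slope at infinity $\mathbf G$. If $y=-\nabla G(x)$, then $\mathbf G(\ell)+\langle y,\ell\rangle\ge0$ for every direction $\ell$. If the inequality is strict for all $\ell\neq0$, then $G+\langle y,\cdot\rangle$ is proper, and its minimizers solve $-\nabla G=y$. Convex duality then computes $\inf\Phi(-\nabla G)$.

On $\cH$, the functional $b_q$ takes the place of $\langle y,\cdot\rangle$. Formally, its gradient at $\varphi$ is a function with profile $q$, arranged in the same order as the final velocity of the geodesic from $0$ to $\varphi$. Such a function need not be unique or smooth. We use the almost optimal rearrangement of Lemma~\ref{lem:select} instead, and we replace minimization by a fixed point argument.

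\subsection{Prescribing the scalar curvature}
Call a functional \emph{coercive} if it is at least $\delta N-C$ for some $\delta,C>0$.

\begin{proposition}\label{prop:exist}
Let $f\in C^\infty(X)$ have $\mu$-mean zero, and assume that $M+b_{f^*}$ is coercive. Then there are $\varphi\in\cH$ and a diffeomorphism $\Psi$ with $S(\varphi)-\bar S=f\circ\Psi$ and $\Psi^*\mu=\mu_\varphi$.
\end{proposition}

\begin{proof}
Let $\cU=\{\varphi\in C^3(X):\omega_\varphi>0\}$, with the $C^3$ topology. Fix $\alpha\in(0,1)$.

\textbf{Step 1. The velocity and the Moser map.} For $\varphi\in\cH$, let $(u^\varphi_t)$ be the geodesic from $0$ to $\varphi$, and put $v_\varphi=\dot u^\varphi_1\in C^0(X)$. Then $\|v_\varphi\|_\infty\le\|\varphi\|_\infty$, and $v_\varphi$ has profile $Q_\varphi$ with respect to $\mu_\varphi$. We claim that $\varphi\mapsto v_\varphi$ extends continuously to $\cU$; compare \cite[Lemma 5.7]{Zha26}.

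Let $\psi\in\cH$ satisfy $\omega_\psi\ge(1-\varepsilon)\omega_\varphi$, where $0<\varepsilon<1$. Then $\eta=\varphi+(\psi-\varphi)/\varepsilon$ is $\omega$-psh. With $K=\|\eta\|_\infty$, the path
\[
(1-\varepsilon)u^\varphi_t+\varepsilon\max\{\eta-(1-t)K,-tK\}
\]
is a subgeodesic from $0$ to $\psi$, so it lies below $u_t^\psi$. Comparing derivatives at $t=1$ gives
\[
v_\psi\le(1-\varepsilon)v_\varphi+\varepsilon K\le v_\varphi+2\varepsilon\|\varphi\|_\infty+\|\psi-\varphi\|_\infty .
\]
By symmetry, $\|v_\varphi-v_\psi\|_\infty\le C\|\varphi-\psi\|_{C^2}$ for smooth $\varphi,\psi$ near any point of $\cU$. The claim follows.

For $\varphi\in\cU$, define vector fields $\xi_s$ by $\iota_{\xi_s}\omega_{s\varphi}=-d^c\varphi$, for $s\in[0,1]$. Let $m_\varphi$ be the inverse of the time-one map of their flow. Then $m_\varphi^*\omega=\omega_\varphi$. For $k\ge1$, the map $\varphi\mapsto m_\varphi$ is continuous from $\cU\cap C^{k+2}$ to the $C^k$ diffeomorphisms. So $\tilde v_\varphi=v_\varphi\circ m_\varphi^{-1}\in C^0(X)$ depends continuously on $\varphi\in\cU$. For smooth $\varphi$, its profile with respect to $\mu$ is $Q_\varphi$.

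\textbf{Step 2. A priori compactness.} Choose $\Lambda>0$ with $\chi=\Ric\omega+\Lambda\omega>0$. By (F3), $M+J_\chi=H+\Lambda J_\omega$ is coercive. Write $F_\varphi=\log(\mu_\varphi/\mu)$. Let $\cA$ be the set of $\varphi\in\cH$ with $\int(F_\varphi-\Lambda\varphi)\,d\mu=0$ that solve
\begin{equation}\label{eq:path}
S(\varphi)-\bar S=(1-t)(\tr_\varphi\chi-\bar\chi)+th
\end{equation}
for some $t\in[0,1]$ and some smooth $h$ satisfying
\begin{equation}\label{eq:adm}
\|h\|_\infty\le\|f\|_\infty,\qquad \int_Xh\,v_\varphi\,d\mu_\varphi\ge b_{f^*}(\varphi)-1 .
\end{equation}
For $\varphi\in\cA$, apply (F4) with $s=1-t$ to the geodesic from $\varphi$ to $0$, whose initial velocity is $-v_\varphi$. With \eqref{eq:adm}, this gives
\[
t(M+b_{f^*})(\varphi)+(1-t)(M+J_\chi)(\varphi)\le1 .
\]
Both functionals are coercive, so $N$ is bounded on $\cA$. The same inequality and (F3) then bound $H$.

Since $S(\varphi)=\tr_\varphi\Ric\omega-\Delta_\varphi F_\varphi$, equation \eqref{eq:path} has the form required in (F5), with
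\[
\eta=\Ric\omega-(1-t)\chi,\qquad k=\bar S-(1-t)\bar\chi+th .
\]
By (F5) and the normalization, $\varphi$ is bounded in $C^{3,\alpha}$ and $F_\varphi$ in $C^{1,\alpha}$. In particular, $\omega_\varphi$ is uniformly equivalent to $\omega$. Thus the $C^3$-closure $\overline\cA$ is a compact subset of $\cU$.

\textbf{Step 3. The right-hand side.} Apply Lemma~\ref{lem:select} to $f$ and $\cK=\{\tilde v_\varphi:\varphi\in\overline\cA\}$. Define
\[
h(\varphi)=g(\tilde v_\varphi)\circ m_\varphi,\qquad\varphi\in\cU .
\]
For each $k\ge1$, this is a continuous map $\cU\cap C^{k+2}\to C^k$. The function $h(\varphi)$ has $\mu_\varphi$-mean zero, and it satisfies \eqref{eq:adm} when $\varphi\in\cH$. If $\varphi\in\cA$, then $h(\varphi)=f\circ\Psi$ with $\Psi=\Theta_{\tilde v_\varphi}\circ m_\varphi$ and $\Psi^*\mu=\mu_\varphi$. It therefore suffices to find $\varphi\in\cA$ with $S(\varphi)-\bar S=h(\varphi)$.

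\textbf{Step 4. The fixed point.} Let $\mathcal B=\{w\in C^{3,\alpha}(X):\int w\,d\mu=0\}$. By the Aubin--Yau theorem, for $w\in\mathcal B$ the equation
\[
\mu_\varphi=e^{\Lambda\varphi+w}\mu
\]
has a unique solution $\varphi=\varphi_w\in\cU\cap C^{5,\alpha}$, which depends continuously on $w$. On bounded subsets of $\mathcal B$, the solutions are bounded in $C^{5,\alpha}$ and uniformly strictly $\omega$-psh. So they form a relatively compact subset of $\cU\cap C^5$. Define $T(w)\in\mathcal B$ by
\[
\Delta_\varphi T(w)=\tr_\varphi\chi-\bar\chi-h(\varphi),\qquad\varphi=\varphi_w .
\]
The right-hand side has $\mu_\varphi$-mean zero. It depends continuously on $w$ in $C^3$, and is bounded in $C^3$ on bounded sets. By the Schauder estimates, $T$ is continuous into $C^{4,\alpha}$ and bounded on bounded sets. Hence $T:\mathcal B\to\mathcal B$ is compact.

Suppose $w=tT(w)$ with $t\in[0,1]$, and let $\varphi=\varphi_w$. If $w\in C^{k,\alpha}$, then $\varphi\in C^{k+2,\alpha}$ and $h(\varphi)\in C^k$, so $w\in C^{k+1,\alpha}$. Thus $\varphi$ is smooth. From $F_\varphi=\Lambda\varphi+w$ we get
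\[
S(\varphi)-\bar S=\tr_\varphi\chi-\bar\chi-\Delta_\varphi w .
\]
So $\varphi$ solves \eqref{eq:path} with $h=h(\varphi)$, and $\varphi\in\cA$.

By Step 2, such $\varphi$ are bounded in $C^{3,\alpha}$, and $h(\varphi)$ is bounded in $C^1$. The Schauder estimates bound $w$ in $C^{2,\alpha}$, and then $\varphi$ in $C^{4,\alpha}$. Now $\varphi$ stays in a compact subset of $\cU\cap C^4$, so $h(\varphi)$ is bounded in $C^2$ and $w$ is bounded in $\mathcal B$. All bounds are independent of $t$. The Leray--Schauder theorem \cite[Theorem 11.3]{GT01} gives a fixed point of $T$, which solves \eqref{eq:path} at $t=1$.
\end{proof}

\subsection{Separation by a geodesic ray}

\begin{proposition}\label{prop:sep}
Let $O\subset\cP\setminus\{0\}$ be non-empty and convex. Suppose that $M+b_q$ is not coercive for any $q\in O$. Then there is $\ell\in\cR^1$, with $Q_\ell$ non-constant, such that
\[
\mm(\ell)+\langle q,Q_\ell\rangle\le0\qquad\text{for all }q\in O .
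\]
\end{proposition}

\begin{proof}
Let $(q_i)$ be a dense sequence in $O$. Fix $j$, and put $F_i=M+(1-1/j)b_{q_i}$ for $i\le j$. No convex combination of the $F_i$ is bounded below. Otherwise $M+b_q\ge b_q/j-C$ for some $q\in O$, and $M+b_q$ would be coercive by Proposition~\ref{prop:profile}(3).

The $F_i$ are geodesically convex. Hence
\[
Y=\{y\in\R^j:\ \text{there is }u\in\cE^1\text{ with }F_i(u)\le y_i\text{ for all }i\}
\]
is convex. If $Y$ missed the orthant $\{y_i<-j\text{ for all }i\}$, a separating hyperplane would give a convex combination of the $F_i$ that is bounded below. So there is $u_j\in\cE^1$ with $F_i(u_j)\le-j$ for all $i\le j$. Normalize it by $E(u_j)=0$. Since $M(u_j)\le-j$, (F3) shows that $T_j=d_1(0,u_j)\to\infty$.

Let $(\ell^j_t)_{t\in[0,T_j]}$ be the unit speed geodesic from $0$ to $u_j$. Convexity of $M$ and Proposition~\ref{prop:profile}(1) give, for large $j$ and $i\le j$,
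\[
M(\ell^j_t)\le\frac t{T_j}M(u_j)\le-t\Big(1-\frac1j\Big)b_{q_i}(\ell^j_1)\le0 .
\]
By the compactness in (F3), the Arzel\`a--Ascoli theorem and (F2), a subsequence converges pointwise in $d_1$ to a ray $\ell\in\cR^1$. It has $E(\ell_1)=0$ and $d_1(0,\ell_1)=1$, so $Q_\ell$ is not constant. As $M$ is lsc and $b_{q_i}$ is continuous, $M(\ell_t)\le-t\langle q_i,Q_\ell\rangle$ for all $t$ and $i$. We conclude by density.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:main}}
Put $\beta=\inf_\cH\Phi(\sigma_\varphi)$. By Proposition~\ref{prop:mw},
\[
\Phi(\sigma_\varphi)\ge\langle\sigma_\varphi,Q_\ell\rangle-\Phi^*(Q_\ell)\ge-\mm(\ell)-\Phi^*(Q_\ell).
\]
Together with (N2), this proves the inequality $\ge$ in both parts. So we may assume $\beta>-\infty$.

\emph{Part 1.} The set $\{\Phi<\beta\}$ is open and convex in $\cP$. If it is empty, then $\beta\le\inf\Phi=-\Phi^*(0)$, and the constant ray is a maximizer. Otherwise let $O=\{\Phi<\beta\}\setminus\{0\}$. This set is dense in $\{\Phi<\beta\}$, and it is convex because $0$ is an extreme point of $\cP$.

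Profiles of smooth functions of mean zero are dense in $\cP$. Indeed, composing a Morse function with its distribution function gives a continuous, uniformly distributed $\rho:X\to[0,1]$. Then $q\circ\rho$ has profile $q$, and it can be approximated uniformly by smooth functions of mean zero.

Suppose that $M+b_q$ is coercive for some $q\in O$. Since $|b_q-b_{q'}|\le\|q-q'\|_\infty N$, we may assume $q=f^*$ with $f$ smooth. Proposition~\ref{prop:exist} then gives $\varphi\in\cH$ with $\sigma_\varphi=q$, contrary to the definition of $\beta$. So Proposition~\ref{prop:sep} applies. It gives a ray $\ell$, with $Q_\ell$ non-constant, such that the affine function
\[
Z(q)=\mm(\ell)+\langle q,Q_\ell\rangle
\]
is non-positive on $\{\Phi<\beta\}$. Hence the open convex set
\[
\{(x,y)\in\R^2:\ x>\Phi(q)-\beta\text{ and }y<Z(q)\text{ for some }q\in\cP\}
\]
misses the origin. By separation, there are $c,a\ge0$, not both zero, with $c(\Phi-\beta)\ge aZ$ on $\cP$. The function $Z$ is unbounded above by Proposition~\ref{prop:profile}(3), so $c>0$. Normalize $c=1$. The inequality then reads
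\[
-a\,\mm(\ell)-\Phi^*(aQ_\ell)\ge\beta ,
\]
so the ray $(\ell_{at})_t$ is a maximizer.

\emph{Part 2.} Let $\ell$ be a maximizer, so that $\mm(\ell)<\infty$. If $Q_\ell$ is constant, then $\mm(\ell)=0$ and $\Phi^*(Q_\ell)=\Phi^*(0)$, and we take $a=0$. Otherwise apply Proposition~\ref{prop:above} and fix $\theta\in(0,1)$. By \eqref{eq:major}, $\Phi^*(\theta Q_{\ell^j})\le\Phi^*(Q_\ell)$ for large $j$. Therefore
\[
\liminf_j\big(-\theta M^{\NA}(\cX_j,\cL_j)-\Phi^*(\theta Q_{\cX_j,\cL_j})\big)\ge-\theta\,\mm(\ell)-\Phi^*(Q_\ell).
\]
By (N2), each term on the left occurs in the supremum of Part 2: make a base change of degree $d$ and take $a=\theta/d$. Let $\theta\to1$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:Lp}]
By duality and approximation, $\|Q\|_{(r)}$ is the supremum of $\int_0^1gQ$ over continuous $g$ with mean zero and $\|g\|_{L^p}\le1$. If $Q$ is nondecreasing, replacing $g$ by $g^*\in\cP$ does not decrease the integral. So for $\Phi=\|\cdot\|_{L^p}$, we have $\Phi^*(Q)=0$ if $\|Q\|_{(r)}\le1$, and $\Phi^*(Q)=\infty$ otherwise. Apply Theorem~\ref{thm:main}.
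\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:convex}]
Both families of inequalities hold on the closure, by Proposition~\ref{prop:mw} and (N2). Conversely, suppose that $q$ satisfies either family. For $\Phi=\|\cdot-q\|_\infty$ we have $\Phi^*(Q)\ge\langle q,Q\rangle$. The corresponding part of Theorem~\ref{thm:main} gives $\inf_\varphi\|\sigma_\varphi-q\|_\infty=0$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:KW}}
The constant ray shows $\lambda(f)\ge0$. Propositions~\ref{prop:mw} and~\ref{prop:profile}(3) give
\[
-\mm(\ell)\le\langle\sigma_0,Q_\ell\rangle\le c_{f^*}^{-1}\|\sigma_0\|_\infty\langle f^*,Q_\ell\rangle,
\]
so $\lambda(f)<\infty$.

\emph{Part 1.} A solution of \eqref{eq:KW} has $\sigma_\varphi=\lambda f^*$, so $\lambda\ge\lambda(f)$ by Proposition~\ref{prop:mw}. Conversely, suppose that there is no solution. By Proposition~\ref{prop:exist}, $M+b_{\lambda f^*}$ is not coercive. Proposition~\ref{prop:sep} with $O=\{\lambda f^*\}$ gives, after rescaling, a ray with $\langle f^*,Q_\ell\rangle=1$ and $-\mm(\ell)\ge\lambda$. Thus $\lambda\le\lambda(f)$.

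\emph{Part 2.} Let $(\varphi,\Psi)$ solve \eqref{eq:KW}, and assume that all Killing potentials of $\omega_\varphi$ are constant. We show that \eqref{eq:KW} is solvable for all $\lambda'$ near $\lambda$. By Part 1, this forces $\lambda>\lambda(f)$.

Solvability is unchanged if we replace $(\omega,f)$ by $(\omega_\varphi,f\circ\Psi)$. So we may assume $S(0)-\bar S=\lambda f$. With the Moser map $m_\psi$ from the proof of Proposition~\ref{prop:exist}, put
\[
\mathcal F(\psi,\lambda')=\big(S(\psi)-\bar S-\lambda'f\circ m_\psi\big)\frac{\mu_\psi}{\mu}.
\]
It sends small $\psi\in C^{4,\alpha}$ of mean zero to functions in $C^{0,\alpha}$ of mean zero. The vector fields defining $m_\psi$ are of class $C^2$ and depend smoothly on $\psi$. So $\psi\mapsto f\circ m_\psi\in C^1(X)$ is continuously differentiable, and hence so is $\mathcal F$.

Define $\zeta_\psi$ by $\iota_{\zeta_\psi}\omega=d^c\psi$. At $0$, the derivative of $\lambda f\circ m_\psi$ is $\zeta_\psi\cdot S(0)$. The derivative of $S(\psi)$ is $-\mathbb L\psi+\zeta_\psi\cdot S(0)$, where $\mathbb L$ is the real Lichnerowicz operator. Thus $\partial_\psi\mathcal F(0,\lambda)=-\mathbb L$. This operator is elliptic and self-adjoint, and its kernel consists of the Killing potentials. It is therefore invertible on functions of mean zero.

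The implicit function theorem gives zeros $(\psi,\lambda')$ of $\mathcal F$ for all $\lambda'$ near $\lambda$. They are smooth: if $\psi\in C^{k,\alpha}$ with $k\ge4$, then $S(\psi)\in C^{k-2}$, and elliptic regularity gives $\psi\in C^{k+1,\alpha}$.

\emph{Part 3.} The inequality $\ge$ follows from (N2). For the converse, let $\ell$ satisfy $\mm(\ell)<0$, and apply Proposition~\ref{prop:above}. Then $\langle f^*,Q_{\ell^j}\rangle\to\langle f^*,Q_\ell\rangle>0$. After base change, the ratios $-M^{\NA}(\cX_j,\cL_j)/\langle f^*,Q_{\ell^j}\rangle$ are among those in the statement, and their lower limit is at least $-\mm(\ell)/\langle f^*,Q_\ell\rangle$. \qed

\begin{proof}[Proof of Corollary~\ref{cor:semi}]
By Theorem~\ref{thm:KW}(3), K-semistability is equivalent to $\lambda(f)=0$ for all $f$. By Theorem~\ref{thm:KW}(1), this is equivalent to the solvability of \eqref{eq:KW} for all $f$ and all $\lambda>0$.
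\end{proof}

\section{Further remarks and questions}

\subsection{The best lower bound for the scalar curvature}\label{ss:min}
Take $\Phi(q)=-q(0)=\int_0^1(1-s)\,dq$. By \eqref{eq:parts}, $\Phi^*(Q)=0$ if $\widehat Q(s)\le1-s$ for all $s$, and $\Phi^*(Q)=\infty$ otherwise. The condition means $\operatorname{ess\,sup}Q-\int Q\le1$. For a test configuration, the left-hand side is $J^{\NA}$ \cite{BHJ17}. Theorem~\ref{thm:main} therefore gives
\[
\sup_{\varphi\in\cH}\min_XS(\varphi)=\bar S+\min\Big(0,\ \inf_{(\cX,\cL)\text{ non-trivial}}\frac{\DF(\cX,\cL)}{J^{\NA}(\cX,\cL)}\Big).
\]
So $c_1(L)$ contains a K\"ahler metric of positive scalar curvature exactly when the right-hand side is positive. The link between this problem and stability thresholds is due to Sha \cite{Sha26}.

\subsection{Open questions}
We have not treated the second part of Xia's theorem, which concerns the Ricci--Calabi energy on Fano manifolds. We expect Theorem~\ref{thm:main} to have an analogue there, with the Ding functional in place of $M$ and $1-e^{\rho_\varphi}$ in place of $S(\varphi)-\bar S$, where $\rho_\varphi$ is the Ricci potential.

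Theorem~\ref{thm:KW} does not decide solvability at $\lambda=\lambda(f)$ in the presence of holomorphic vector fields. Finally, the maximum over rays in Theorem~\ref{thm:main} is always attained, but our argument does not say when the supremum over test configurations is.

\end{document}
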